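\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Net{{\mathcal N}}
\def\Dy{{\mathcal D}}
\def\Class{{\mathcal F}}
\def\Sph{{\rm S}}
\def\Id{{\rm Id}}
\def\supp{{\rm supp}\,}
\def\eps{\varepsilon}
\def\ind{{\bf 1}}

\begin{document}

\title{Covariance estimation for heavy-tailed distributions by sample compression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $p>2$ and $B\geq 1$, and let $X_1,\dots,X_N$ be i.i.d.\ centered isotropic vectors in $\R^n$
whose one-dimensional marginals have $p$-th moments at most $B$.
We give a short elementary proof that, outside an event of probability $\frac1n$,
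their sample covariance matrix $\Sigma_N$ obeys
$$\|\Sigma_N-\Id_n\|_{2\to 2}\leq \nu(p)\Bigl(\frac{1}{N}\max_{i\leq N}\|X_i\|^2
+B^{2/p}\Bigl(\frac{n}{N}\Bigr)^{1-2/\min(p,4)}\Bigr).$$
This is a theorem of K.~Tikhomirov, with its logarithmic term removed.
As a consequence, the Bai--Yin rate holds already for $p=4$.
\end{abstract}

\section{Introduction}

Let $X$ be a centered random vector in $\R^n$ with an invertible covariance matrix $\Sigma$,
and let $X_1,\dots,X_N$ be independent copies of $X$.
How well does {\it the sample covariance matrix} $\Sigma_N:=\frac1N\sum_{i=1}^N X_i{X_i}^T$
approximate $\Sigma$ in the spectral norm $\|\cdot\|_{2\to2}$?
When the coordinates of $X$ are i.i.d.\ with a finite fourth moment, the Bai--Yin theorem \cite{BY93}
shows that the relative error is asymptotically of order $\sqrt{n/N}$.
For log-concave vectors, the question was raised in \cite{KLS97}, studied in \cite{B99,R99},
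and settled in \cite{ALPT10,ALPT11}.

We are concerned with vectors about which only a moment bound is known.
For $p>2$ and $B\geq1$, say that the distribution of $X$ is in $\Class(n,p,B)$ if
$$\Exp|\langle X,a\rangle|^p\leq B\,\langle a,\Sigma a\rangle^{p/2},\qquad a\in\R^n.$$
Following the works \cite{V12a,SV13,MP14,GLPT17}, which need either more moments or further hypotheses,
K.~Tikhomirov \cite[Theorem~1]{T18} treated the whole range $p>2$.
He proved that for $N\geq 2n$, with probability at least $1-\frac1n$,
\begin{equation}\label{eq: known}
\begin{split}
\nu(p)^{-1}\frac{\|\Sigma_N-\Sigma\|_{2\to2}}{\|\Sigma\|_{2\to2}}
\leq\frac1N\max_{i\leq N}\langle X_i,\Sigma^{-1}X_i\rangle
&+B^{2/p}\Bigl(\frac nN\Bigr)^{1-2/p}\log^4\frac Nn\\
&+B^{2/p}\Bigl(\frac nN\Bigr)^{1-2/\min(p,4)},
\end{split}
\end{equation}
where $\nu:(2,\infty)\to\R_+$ is a non-increasing function.

The aim of this note is to give a simple proof of \eqref{eq: known}.
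The argument turns out to give more, since the term with the logarithm never appears.

\begin{theor}\label{t: main}
Let $p>2$, $B\geq1$, and put $\nu(p):=10^4\,(\min(p,4)-2)^{-2}$.
Suppose that the distribution of $X$ is in $\Class(n,p,B)$. Then for every $N\geq 1$,
with probability at least $1-\frac1n$,
$$\nu(p)^{-1}\frac{\|\Sigma_N-\Sigma\|_{2\to2}}{\|\Sigma\|_{2\to2}}
\leq\frac1N\max_{i\leq N}\langle X_i,\Sigma^{-1}X_i\rangle
+B^{2/p}\Bigl(\frac nN\Bigr)^{1-2/\min(p,4)}.$$
\end{theor}

The function $\nu$ is non-increasing, so Theorem~\ref{t: main} contains \eqref{eq: known}.
We single out the case of {\it isotropic} vectors ($\Sigma=\Id_n$) with at least four moments.

\begin{cor}\label{c: main}
Let $p\geq4$, and let $X$ be centered and isotropic, with $\Exp|\langle X,a\rangle|^p\leq B$ for all unit vectors $a$. Then
$$\Prob\Bigl\{\|\Sigma_N-\Id_n\|_{2\to2}\leq 2500\Bigl(\frac1N\max_{i\leq N}\|X_i\|^2
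+B^{2/p}\sqrt{\frac nN}\Bigr)\Bigr\}\geq1-\frac1n.$$
\end{cor}

In \cite{T18}, such a bound was obtained for $p>4$, with a constant depending on $p$,
and the logarithm at $p=4$ was suspected to be unnecessary.
The Bai--Yin rate for $p=4$ is also recorded as an open problem in \cite{AZ26}.

\bigskip

Theorem~\ref{t: main} is a rescaled special case of the next statement, in which
the vectors need not be centered, isotropic or identically distributed.

\begin{theor}\label{t: general}
Let $2<p\leq4$, and let $Y_1,\dots,Y_N$ be independent random vectors in $\R^n$ such that
\begin{equation}\label{eq: moment}
\sum_{i=1}^N\Exp|\langle Y_i,v\rangle|^p\leq n\|v\|^p\quad\mbox{for all }v\in\R^n.
\end{equation}
Then, with probability at least $1-\frac1n$,
$$\Bigl\|\sum_{i=1}^N\bigl(Y_i{Y_i}^T-\Exp Y_i{Y_i}^T\bigr)\Bigr\|_{2\to2}
\leq\frac{10^4}{(p-2)^2}\Bigl(n+\max_{i\leq N}\|Y_i\|^2\Bigr).$$
\end{theor}

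As in \cite{B99,ALPT10} and later papers, we split the coefficients $\langle Y_i,a\rangle$ into small and large ones.
The small ones are routine, and the difficulty is to bound the sum of squares of the large ones uniformly in $a$.
In \cite{T18}, this is done by decoupling, chaining over nets of sparse vectors,
a sparsification based on Kesten's anti-concentration inequality, and a coloring of a random graph built from the sample.
The dimension-free version for $p>4$ in \cite{AZ26}, on which \cite{JMSW24} builds, takes the same route.

We use none of these tools. Our proof has two ingredients.
The first is a deterministic Compression Lemma: at every dyadic level $t$, a greedy procedure replaces $a$
by an integer combination of rescaled sample vectors, changing no coefficient by more than $t$.
The procedure passes from one level to the next without restarting, so all levels are paid for
out of the single budget $\|a\|^2=1$.
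The second is a first moment bound over all integer combinations.
It shows that a cheap combination cannot have large inner products with many sample vectors.

Both ingredients have classical sources. The greedy step and its potential function are those of the
relaxation method for linear inequalities \cite{A54,MS54} and of Novikoff's analysis of the perceptron \cite{N62}.
Describing a vector by a few sample points and testing it on the others is the sample compression
argument of Littlestone and Warmuth \cite{LW86}. It was combined with the perceptron in \cite{GHW00,GHS05}.
For empirical moments, sparse approximation by random sampling was used by R.~Vershynin \cite{V11,V12a}
and in the Sparsifying Lemma of \cite{T18}.
What we add is the common budget for all levels, and a weighting of the sample points by their norms,
which removes the logarithm.

Section~\ref{s: prelim} contains the notation and three simple lemmas.
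The Compression Lemma is proved in Section~\ref{s: det}, and the large coefficients are bounded in Section~\ref{s: prob}.
Theorems~\ref{t: general} and~\ref{t: main} are deduced in Section~\ref{s: proof}.

\section{Preliminaries}\label{s: prelim}

We write $\|\cdot\|$ for the Euclidean norm, $\Sph^{n-1}$ for the unit sphere,
and $e_1,\dots,e_n$ for the coordinate vectors of $\R^n$. Logarithms are natural.
For $z\in\Z^N$, we put $\|z\|_1:=\sum_j|z_j|$ and $\supp z:=\{j:\,z_j\neq0\}$.
Until the proof of Theorem~\ref{t: general} is complete, $p$ and $Y_1,\dots,Y_N$ are as in that theorem, and
$$\eps:=\frac{p-2}{2}\in(0,1],\qquad R:=\max_{i\leq N}\|Y_i\|,\qquad \Dy:=\{2,4,8,\dots\}.$$

We quote only two textbook facts. Both are used for the small coefficients alone.

\begin{lemma}[{see \cite[Lemmas~5.2 and~5.4]{V12b}}]\label{l: net}
There is a set $\Net\subset\Sph^{n-1}$ with $|\Net|\leq 9^n$ such that
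$\|M\|_{2\to2}\leq2\max_{a\in\Net}|\langle Ma,a\rangle|$ for every symmetric $n\times n$ matrix $M$.
\end{lemma}

\begin{lemma}[{Bernstein's inequality, see \cite[Section~2.8]{BLM13}}]\label{l: bernstein}
Let $\xi_1,\dots,\xi_N$ be independent, with values in $[0,b]$ and $\sum_i\Exp{\xi_i}^2\leq\sigma^2$. Then
$$\Prob\Bigl\{\Bigl|\sum_{i=1}^N(\xi_i-\Exp\xi_i)\Bigr|\geq s\Bigr\}
\leq2\exp\Bigl(-\frac{s^2}{2\sigma^2+2bs/3}\Bigr),\qquad s>0.$$
\end{lemma}

The third lemma is a smooth way of saying that, on average, at most about $n$ of the vectors are longer than $\sqrt n$.
Here and below, $\exp(-n/\|Y_j\|^2)$ means $0$ when $Y_j=0$.

\begin{lemma}\label{l: norms}
We have $\sum_{j=1}^N\Exp\exp(-n/\|Y_j\|^2)\leq n$.
\end{lemma}
\begin{proof}
For $x>0$ we have $e^{-1/x}\leq\min(1,x^2)\leq x^{p/2}$. Together with Jensen's inequality, this gives
$$\exp(-n/\|Y_j\|^2)\leq\Bigl(\frac1n\sum_{k=1}^n\langle Y_j,e_k\rangle^2\Bigr)^{p/2}
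\leq\frac1n\sum_{k=1}^n|\langle Y_j,e_k\rangle|^p.$$
Take expectations, sum over $j$, and apply \eqref{eq: moment} to each $e_k$.
\end{proof}

\section{Large coefficients --- Deterministic estimates}\label{s: det}

In this section the vectors $Y_1,\dots,Y_N$ are fixed and arbitrary.
Call $z\in\Z^N$ {\it admissible} if $Y_j\neq0$ for all $j\in\supp z$.
For such $z$, define a vector $v(z)$ and its {\it cost} $c(z)$ by
$$v(z):=\sum_{j\in\supp z}z_j\frac{Y_j}{\|Y_j\|^2},\qquad
c(z):=\sum_{j\in\supp z}\frac{|z_j|}{\|Y_j\|^2}.$$

\begin{lemma}[Compression Lemma]\label{l: compression}
For every $a\in\Sph^{n-1}$ there are admissible vectors $z^{(t)}$, $t\in\Dy$, such that
the residuals $r^{(t)}:=a-t\,v(z^{(t)})$ satisfy
\begin{equation}\label{eq: residual}
\|r^{(t)}\|\leq1\quad\mbox{and}\quad\max_{i\leq N}|\langle Y_i,r^{(t)}\rangle|\leq t\qquad\mbox{for all }t\in\Dy,
\end{equation}
and, moreover,
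\begin{equation}\label{eq: budget}
\sum_{t\in\Dy}t^2c(z^{(t)})\leq2.
\end{equation}
\end{lemma}
\begin{proof}
For $t\geq R$ take $z^{(t)}:=0$. Then $r^{(t)}=a$, and \eqref{eq: residual} holds.
The other levels are treated in decreasing order.

Suppose that $t<R$ and that $z^{(2t)}$ has been constructed.
Start from $z:=2z^{(2t)}$, for which the residual $r:=a-t\,v(z)$ equals $r^{(2t)}$.
As long as there is an index $j$ with $|\langle Y_j,r\rangle|>t$, add the sign $\sigma$ of $\langle Y_j,r\rangle$
to the coordinate $z_j$. Such a step keeps $z$ admissible and increases $c(z)$ by at most $1/\|Y_j\|^2$.
The new residual has squared norm
$$\Bigl\|r-\frac{\sigma t\,Y_j}{\|Y_j\|^2}\Bigr\|^2
=\|r\|^2-\frac{2t|\langle Y_j,r\rangle|-t^2}{\|Y_j\|^2}
\leq\|r\|^2-\frac{t^2}{\|Y_j\|^2}.$$
Thus every step lowers $\|r\|^2$ by at least $t^2/R^2$, so the procedure stops.
Let $z^{(t)}$ be its output. It satisfies \eqref{eq: residual}.

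The same computation shows that no step increases $\|r\|^2+t^2c(z)$.
Comparing the final value of this quantity with the initial one, we get
$$t^2c(z^{(t)})\leq\|r^{(2t)}\|^2-\|r^{(t)}\|^2+\tfrac12\,(2t)^2c(z^{(2t)}).$$
Sum this over $t\in\Dy$ with $t<R$. The squared norms telescope, so
the finite sum $S:=\sum_{t\in\Dy}t^2c(z^{(t)})$ satisfies $S\leq1+S/2$. This is \eqref{eq: budget}.
\end{proof}

\section{Large coefficients --- Probabilistic estimates}\label{s: prob}

Now the vectors are random again. For an admissible $z$, let
$$K(z):=\bigl|\{i\leq N:\,|\langle Y_i,v(z)\rangle|>1\}\bigr|.$$
The next lemma bounds $K(z)$ in terms of the cost of $z$.
Its proof uses the fact that, for a fixed $z$, the vector $v(z)$ is independent of the sample points outside $\supp z$.

\begin{lemma}\label{l: counting}
With probability at least $1-\frac1{2n}$, for all $t\in\Dy$ and all admissible $z$ with $\|v(z)\|\leq2/t$ we have
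$$\eps K(z)\leq4+4(R^2+n)\,c(z)+30\,n\,t^{-2-\eps}.$$
\end{lemma}
\begin{proof}
Fix $t\in\Dy$. Introduce the weights
$$\theta_j:=t^{-3}\exp(-n/\|Y_j\|^2)\leq\tfrac18,\qquad w(z):=\prod_{j\in\supp z}{\theta_j}^{|z_j|},$$
so that $w(z)=t^{-3\|z\|_1}e^{-nc(z)}$ for admissible $z$. Consider the random variable
$$M_t:=\sum_{\substack{z\ {\rm admissible},\\ \|v(z)\|\leq2/t}}t^{\,\eps K(z)-\|z\|_1}\,w(z).$$

To estimate its mean, fix $z\in\Z^N$ and condition on $(Y_j)_{j\in\supp z}$.
This determines $w(z)$, whether $z$ occurs in the sum, and, if it does, the vector $v=v(z)$.
Assume that it does, and write $\Exp'$, $\Prob'$ for the conditional expectation and probability.
The indices in $\supp z$ contribute at most $\|z\|_1$ to $K(z)$.
Hence, by independence, Markov's inequality and \eqref{eq: moment},
\begin{align*}
\Exp'\,t^{\,\eps K(z)-\|z\|_1}
&\leq\prod_{i\notin\supp z}\bigl(1+t^{\eps}\,\Prob'\{|\langle Y_i,v\rangle|>1\}\bigr)\\
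&\leq\exp\bigl(t^{\eps}\,n\,(2/t)^p\bigr)\leq\exp\bigl(16\,n\,t^{-2-\eps}\bigr),
\end{align*}
where we used $\eps\leq1$ and $p=2+2\eps\leq4$. On the other hand, by independence and Lemma~\ref{l: norms},
$$\sum_{z\in\Z^N}\Exp\,w(z)=\prod_{j=1}^N\Exp\Bigl(1+2\sum_{k\geq1}{\theta_j}^k\Bigr)
\leq\prod_{j=1}^N(1+3\,\Exp\theta_j)\leq\exp\bigl(3\,n\,t^{-3}\bigr).$$
Therefore $\Exp M_t\leq\exp(19\,n\,t^{-2-\eps})$.
Markov's inequality and the bound $e^{-x}\leq\frac1{2x}$ for $x>0$ now give
$$\Prob\bigl\{M_t>t^4\exp(20\,n\,t^{-2-\eps})\bigr\}\leq t^{-4}\exp(-n\,t^{-3})\leq\frac1{2nt}.$$

Since $\sum_{t\in\Dy}1/t=1$, with probability at least $1-\frac1{2n}$ we have
$M_t\leq t^4\exp(20\,n\,t^{-2-\eps})$ for all $t\in\Dy$ at once.
The same bound then holds for each term of $M_t$. Taking logarithms, we obtain
$$\eps K(z)\leq4+4\|z\|_1+\frac{n\,c(z)+20\,n\,t^{-2-\eps}}{\log t}.$$
To finish, use $\|z\|_1\leq R^2c(z)$ and $\log t\geq\log2>2/3$.
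\end{proof}

The two lemmas together control the large coefficients in all directions.

\begin{prop}\label{p: large}
With probability at least $1-\frac1{2n}$, for all $a\in\Sph^{n-1}$,
$$\sum_{i=1}^N\langle Y_i,a\rangle^2\,\ind_{\{|\langle Y_i,a\rangle|>4\}}\leq\frac{900}{\eps^2}\,(R^2+n).$$
\end{prop}
\begin{proof}
We work on the event of Lemma~\ref{l: counting}.
Given $a\in\Sph^{n-1}$, take the vectors $z^{(t)}$ from Lemma~\ref{l: compression}.
By \eqref{eq: residual}, we have $\|v(z^{(t)})\|\leq2/t$, and
$|\langle Y_i,a\rangle|>2t$ implies $|\langle Y_i,v(z^{(t)})\rangle|>1$.
So at most $K(z^{(t)})$ of the numbers $|\langle Y_i,a\rangle|$ lie in $(2t,4t]$, and none do if $t\geq R/2$.
These intervals cover $(4,\infty)$, so the sum in question is at most
$$16\sum_{t\in\Dy,\ t<R/2}t^2K(z^{(t)})
\leq\frac{16}{\eps}\sum_{t\in\Dy,\ t<R/2}\Bigl(4t^2+4(R^2+n)\,t^2c(z^{(t)})+30\,n\,t^{-\eps}\Bigr).$$
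The first terms in the brackets add up to at most $2R^2$. By \eqref{eq: budget}, the second terms add up to at most $8(R^2+n)$.
The third terms add up to at most $30n/(2^\eps-1)\leq45n/\eps$.
The total is at most $53(R^2+n)/\eps$, and $16\cdot53\leq900$.
\end{proof}

\begin{rem}
The factor $\exp(-n/\|Y_j\|^2)$ in $\theta_j$ is what removes $\log\frac Nn$.
By Lemma~\ref{l: norms}, it makes the sum over $z$ behave as if there were only $n$ sample points to choose from.
Its price is the term $n\,c(z)$, which \eqref{eq: budget} already controls.
\end{rem}

\section{Proof of Theorem~\ref{t: main}}\label{s: proof}

The rest of the argument is the usual truncation on a net, as in \cite{ALPT10}, followed by a change of scale.

\begin{proof}[Proof of Theorem~\ref{t: general}]
Let $\Net$ be the set from Lemma~\ref{l: net}. For $a\in\Net$, write $\langle Y_i,a\rangle^2=\xi_i(a)+\eta_i(a)$, where
$$\xi_i(a):=\langle Y_i,a\rangle^2\,\ind_{\{|\langle Y_i,a\rangle|\leq4\}},\qquad
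\eta_i(a):=\langle Y_i,a\rangle^2\,\ind_{\{|\langle Y_i,a\rangle|>4\}}.$$
We have $\xi_i(a)^2\leq16|\langle Y_i,a\rangle|^p$ and $\eta_i(a)\leq|\langle Y_i,a\rangle|^p$, so \eqref{eq: moment} gives
$$\sum_{i=1}^N\Exp\,\xi_i(a)^2\leq16n,\qquad\sum_{i=1}^N\Exp\,\eta_i(a)\leq n.$$
By Lemma~\ref{l: bernstein} with $b=16$, $\sigma^2=16n$, $s=64n$, and the union bound,
$$\Prob\Bigl\{\max_{a\in\Net}\Bigl|\sum_{i=1}^N\bigl(\xi_i(a)-\Exp\,\xi_i(a)\bigr)\Bigr|\geq64n\Bigr\}
\leq2\cdot9^ne^{-5n}\leq2e^{-2n}\leq\frac1{2n}.$$
The sums $\sum_i\eta_i(a)$ are bounded by Proposition~\ref{p: large}.
Hence, by Lemma~\ref{l: net}, with probability at least $1-\frac1n$,
$$\Bigl\|\sum_{i=1}^N\bigl(Y_i{Y_i}^T-\Exp Y_i{Y_i}^T\bigr)\Bigr\|_{2\to2}
\leq2\Bigl(64n+n+\frac{900}{\eps^2}(R^2+n)\Bigr)\leq\frac{2500}{\eps^2}(R^2+n).$$
Since $\eps=(p-2)/2$, this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: main}]
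Set
$$q:=\min(p,4),\qquad L:=B^{1/p}\Bigl(\frac Nn\Bigr)^{1/q},\qquad Y_i:=L^{-1}\Sigma^{-1/2}X_i.$$
By H\"older's inequality, $\Exp|\langle\Sigma^{-1/2}X,v\rangle|^q\leq B^{q/p}\|v\|^q$ for all $v\in\R^n$.
So the vectors $Y_i$ satisfy \eqref{eq: moment} with the exponent $q\in(2,4]$. Further,
$$\Sigma_N-\Sigma=\frac{L^2}{N}\,\Sigma^{1/2}\Bigl(\sum_{i=1}^N\bigl(Y_i{Y_i}^T-\Exp Y_i{Y_i}^T\bigr)\Bigr)\Sigma^{1/2}.$$
By Theorem~\ref{t: general}, with probability at least $1-\frac1n$,
$$\frac{\|\Sigma_N-\Sigma\|_{2\to2}}{\|\Sigma\|_{2\to2}}
\leq\frac{10^4}{(q-2)^2}\Bigl(\frac{L^2n}{N}+\frac1N\max_{i\leq N}L^2\|Y_i\|^2\Bigr).$$
Here $L^2n/N=B^{2/p}(n/N)^{1-2/q}$ and $L^2\|Y_i\|^2=\langle X_i,\Sigma^{-1}X_i\rangle$, which proves the theorem.
\end{proof}

\bigskip

We close with a word on sharpness. Neither term of Corollary~\ref{c: main} can be dropped:
one always has $\|\Sigma_N-\Id_n\|_{2\to2}\geq\frac1N\max_i\|X_i\|^2-1$,
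and Gaussian vectors have an error of order $\sqrt{n/N}$ for $N\geq n$.
For $2<p<4$, Tikhomirov \cite{T18} asks whether the rate improves to $\sqrt{n/N}$
when $\|X\|\leq C\sqrt n$ almost surely. Theorem~\ref{t: main} does not answer that question.

\begin{thebibliography}{99}

\bibitem{AZ26}
P. Abdalla, N. Zhivotovskiy,
Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails,
J. Eur. Math. Soc. {\bf 28} (2026), no.~4, 1809--1847. arXiv:2205.08494

\bibitem{ALPT10}
R. Adamczak, A.E. Litvak, A. Pajor, N. Tomczak-Jaegermann,
Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles,
J. Amer. Math. Soc. {\bf 23} (2010), no.~2, 535--561.

\bibitem{ALPT11}
R. Adamczak, A.E. Litvak, A. Pajor, N. Tomczak-Jaegermann,
Sharp bounds on the rate of convergence of the empirical covariance matrix,
C. R. Math. Acad. Sci. Paris {\bf 349} (2011), no.~3-4, 195--200.

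\bibitem{A54}
S. Agmon, The relaxation method for linear inequalities,
Canad. J. Math. {\bf 6} (1954), 382--392.

\bibitem{BY93}
Z.D. Bai, Y.Q. Yin, Limit of the smallest eigenvalue of a large-dimensional sample covariance matrix,
Ann. Probab. {\bf 21} (1993), no.~3, 1275--1294.

\bibitem{BLM13}
S. Boucheron, G. Lugosi, P. Massart, {\it Concentration inequalities},
Oxford Univ. Press, Oxford, 2013.

\bibitem{B99}
J. Bourgain, Random points in isotropic convex sets, in {\it Convex geometric analysis (Berkeley, CA, 1996)},
53--58, Math. Sci. Res. Inst. Publ., 34, Cambridge Univ. Press, Cambridge, 1999.

\bibitem{GHS05}
T. Graepel, R. Herbrich, J. Shawe-Taylor,
PAC-Bayesian compression bounds on the prediction error of learning algorithms for classification,
Mach. Learn. {\bf 59} (2005), 55--76.

\bibitem{GHW00}
T. Graepel, R. Herbrich, R.C. Williamson, From margin to sparsity,
in {\it Advances in Neural Information Processing Systems 13} (2000), 210--216.

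\bibitem{GLPT17}
O. Gu\'edon, A.E. Litvak, A. Pajor, N. Tomczak-Jaegermann,
On the interval of fluctuation of the singular values of random matrices,
J. Eur. Math. Soc. {\bf 19} (2017), no.~5, 1469--1505.

\bibitem{JMSW24}
M. Jirak, S. Minsker, Y. Shen, M. Wahl,
Concentration and moment inequalities for sums of independent heavy-tailed random matrices,
arXiv:2407.12948

\bibitem{KLS97}
R. Kannan, L. Lov\'asz, M. Simonovits, Random walks and an $O^*(n^5)$ volume algorithm for convex bodies,
Random Structures Algorithms {\bf 11} (1997), no.~1, 1--50.

\bibitem{LW86}
N. Littlestone, M. Warmuth, Relating data compression and learnability,
Technical report, University of California, Santa Cruz, 1986.

\bibitem{MP14}
S. Mendelson, G. Paouris, On the singular values of random matrices,
J. Eur. Math. Soc. {\bf 16} (2014), no.~4, 823--834.

\bibitem{MS54}
T.S. Motzkin, I.J. Schoenberg, The relaxation method for linear inequalities,
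Canad. J. Math. {\bf 6} (1954), 393--404.

\bibitem{N62}
A.B.J. Novikoff, On convergence proofs on perceptrons,
in {\it Proceedings of the Symposium on the Mathematical Theory of Automata}, vol.~12 (1962), 615--622.

\bibitem{R99}
M. Rudelson, Random vectors in the isotropic position,
J. Funct. Anal. {\bf 164} (1999), no.~1, 60--72.

\bibitem{SV13}
N. Srivastava, R. Vershynin, Covariance estimation for distributions with $2+\varepsilon$ moments,
Ann. Probab. {\bf 41} (2013), no.~5, 3081--3111.

\bibitem{T18}
K. Tikhomirov, Sample covariance matrices of heavy-tailed distributions,
Int. Math. Res. Not. IMRN {\bf 2018}, no.~20, 6254--6289. arXiv:1606.03557

\bibitem{V11}
R. Vershynin, Approximating the moments of marginals of high-dimensional distributions,
Ann. Probab. {\bf 39} (2011), no.~4, 1591--1606.

\bibitem{V12a}
R. Vershynin, How close is the sample covariance matrix to the actual covariance matrix?,
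J. Theoret. Probab. {\bf 25} (2012), no.~3, 655--686.

\bibitem{V12b}
R. Vershynin, Introduction to the non-asymptotic analysis of random matrices,
in {\it Compressed sensing}, 210--268, Cambridge Univ. Press, Cambridge, 2012.

\end{thebibliography}
\end{document}
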